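\documentclass[11pt]{article}

\usepackage[a4paper,margin=29mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage{booktabs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\Fb}{\overline F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\pD}{{}^{p}\mathrm D}
\newcommand{\eps}{\varepsilon}
\newcommand{\BCH}{\operatorname{BCH}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\AS}{\operatorname{AS}}

\title{The Covering Radius of Binary Primitive BCH Codes\\ over Fields of Polynomial Size}
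\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\BCH(e,m)$ be the binary primitive $e$-error-correcting BCH code of
length $2^m-1$. We prove that its covering radius is
\[
\rho\bigl(\BCH(e,m)\bigr)=2e-1
\]
whenever $2^m\ge(2e)^{C}$, where $C$ is an absolute constant. Earlier results
required a field of size at least exponential in $e$. For large $e$, under the
same condition, we also classify the deep holes and count exactly the cosets of
each minimum weight between $(2-\frac1{240})e+1$ and $2e-1$. The main
ingredient is a representation stability theorem, with a linear range, for the
variety of roots of polynomials with constant derivative in characteristic two.
\end{abstract}

\section{Introduction}

The covering radius $\rho(\mathcal C)$ of a binary linear code $\mathcal C$ is
the largest Hamming distance from a word of the ambient space to $\mathcal C$,
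and the words at this distance are called deep holes. Given a parity-check
matrix, let $w(s)$ be the least number of columns whose sum is the syndrome $s$.
This is the minimum weight of the corresponding coset, and
$\rho(\mathcal C)=\max_s w(s)$. The covering radius is the first of the
generalized covering radii $\rho_r$ of \cite{EFS}.

Let $e\ge2$, $q=2^m$ and $F=\F_q$. The binary primitive narrow-sense BCH code
$\BCH(e,m)$ of length $q-1$ and designed distance $2e+1$ has the parity-check
columns
\[
h_e(x)=(x,x^3,\ldots,x^{2e-1})\in F^e,\qquad x\in F^\times .
\]
We use the same formula for every $x$ in the algebraic closure $\Fb$. When
$2e-1\le2^{\lceil m/2\rceil}$, every element of $F^e$ is a syndrome
\cite[Lemmas~8 and~9]{AKS}, and we assume this throughout.

For fixed $e$ and sufficiently large $m$, the covering radius is known to be
$2e-1$. Our main result shows that $e$ may be as large as a fixed power of the
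length.

\begin{theorem}\label{thm:radius}
Let $e\ge2$. If $2^m\ge(2e)^{10000}$, then
\[
\rho\bigl(\BCH(e,m)\bigr)=2e-1 .
\]
\end{theorem}

The code is defined only when $m>\log_2(2e)$. The condition on $m$ is therefore
optimal up to the constant factor, which we have not tried to minimize. The
proof also determines the upper end of the coset weight distribution.

\begin{theorem}\label{thm:cosets}
Let $e\ge2500$ and $q=2^m\ge(2e)^{10000}$. For every integer $c$ with
$2\le c\le e/240$, the code $\BCH(e,m)$ has exactly
\[
q^c-q^{c-1}-\binom{q-1}{c}
\]
cosets of minimum weight $2e+1-c$. The syndromes of its deep holes are the
$(q-1)(q+2)/2$ vectors
\[
(0,\ldots,0,\gamma)\quad(\gamma\in F^\times),
\qquad
h_e(\alpha)+h_e(\alpha^q)\quad(\alpha\in\F_{q^2}\setminus F).
\]
\end{theorem}

Both theorems require an $F$-point on a variety
$h_e(x_1)+\cdots+h_e(x_n)=s$ with $n$ close to $2e$. The available bounds on its
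degree and Betti numbers have size $e^{O(e)}$. A Lang--Weil estimate saves a
single factor $\sqrt q$ against them, whereas we need to save $q^{\Omega(e)}$.
We sort the syndromes by a numerical invariant, their complexity. When it is
large, the variety has the same high-degree cohomology as for a generic
syndrome. When it is small, we must instead find a polynomial
$A(x^2)+\gamma x$ which satisfies some linear conditions and splits over $F$
apart from a prescribed factor. For this we show that, up to a degree linear in
$e$, the cohomology of the variety of roots comes from subsets of few roots
(Theorem~\ref{thm:stability}). The proof is an induction in which the roots
are made to collide in two large clusters.

The history of the problem is as follows. For fixed $e$ and large $m$,
Helleseth \cite{Helleseth} proved $\rho\le2e+1$, Tiet\"av\"ainen
\cite{Tietavainen} proved $\rho\le2e$, and Vl\u adu\c t and Skorobogatov
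\cite{VS} proved $\rho=2e-1$. Levy-dit-Vehel and Litsyn \cite{LL} lowered the
threshold for $\rho\le2e$. Cohen \cite[Theorem~1.1]{Cohen} reduced the problem
to the splitting of a polynomial and showed that
\begin{equation}\label{eq:Cohen}
\rho\bigl(\BCH(e,m)\bigr)=2e-1
\qquad\text{if}\qquad
2^m>\bigl[(2e-3)(2e-1)!\bigr]^2 ,
\end{equation}
a range later enlarged by Kavut and Tutdere \cite{KT}. Recently Xiong, Yip and
Zullo \cite{XYZ} used a smooth point at infinity of the power-sum variety to
prove $\rho_r\le(r+1)e-1$ for $2^m>2((2e-1)!!)^{4r}$. Belinsky and
Zabokritskiy \cite{BZ} improved this threshold for large $r$. To our knowledge,
all earlier thresholds for $\rho=2e-1$ are at least exponential in $e$, so they
allow a number of errors at most logarithmic in the length.

We start from the variety of \cite{XYZ} with $r=1$, but we have to study its
singular points at infinity as well as its smooth ones. For large complexity
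we adapt the vanishing-cycle method that Sawin \cite{Sawin}, following Katz,
applied to short intervals in function fields. The use of representation
stability to count points goes back to Church, Ellenberg and Farb \cite{CEF}.

\medskip

Section~\ref{sec:lower} defines the complexity and gives the lower bounds.
Section~\ref{sec:tools} collects facts about \'etale cohomology, and
Section~\ref{sec:large} treats large complexity. Sections~\ref{sec:geometry}
and~\ref{sec:split} contain the geometry needed for small complexity. The two
theorems are deduced in Section~\ref{sec:effective}.

\section{Lower bounds}\label{sec:lower}

For a monic $g\in\Fb[x]$, let $p_j(g)$ be the $j$-th power sum of its roots, and
put $\sigma(g)=(p_1(g),p_3(g),\ldots,p_{2e-1}(g))$. A \emph{presentation} of
$s\in F^e$ is a pair $(g,k)$ in which $g\in\Fb[x]$ is monic and squarefree,
$g(0)\ne0$, and $s+\sigma(g)$ has exactly $e-k$ leading zero coordinates. Its
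\emph{size} is $\deg g+2k$. The \emph{complexity} $c(s)$ is the least size of a
presentation of $s$.

\begin{proposition}\label{prop:lower}
Suppose that $s$ has a presentation $(g,k)$ of size $c\le e$. Then $c(s)=c$ and
$g\in F[x]$. If $k=0$ and $g$ splits over $F$, then $w(s)=c$. Otherwise
\[
w(s)\ge2e+1-c .
\]
For $1\le c\le e$, exactly $q^c-q^{c-1}$ syndromes have complexity $c$.
\end{proposition}

\begin{proof}
Let $(g_1,k_1)$ be a different presentation, and put $t=e-\max\{k,k_1\}$. The
symmetric difference of the root sets of $g$ and $g_1$ is a nonempty subset of
$\Fb^\times$. Its first $2t$ power sums vanish, since $p_{2j}=p_j^2$. By the
Vandermonde determinant it has at least $2t+1$ elements. Hence the two sizes
add up to at least $2e+1$.

Thus $(g,k)$ is the only presentation of size at most $2e-c$. In particular it
is fixed by Frobenius. A set of $w$ columns with sum $s$ gives a presentation of
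size $w$ with $k=0$, and the assertions about $w(s)$ follow.

By uniqueness, it remains to count the choices of $g$ and $s+\sigma(g)$ by size.
Their generating function, up to degree $e$, is
\[
\frac{1-qT^2}{(1-qT)(1+T)}\cdot\frac{1-T^2}{1-qT^2}=\frac{1-T}{1-qT}.\qedhere
\]
\end{proof}

The syndrome $(0,\ldots,0,1)$ has the presentation $(1,1)$ of size $2$. This
recovers the classical bound $\rho(\BCH(e,m))\ge2e-1$.

\section{Cohomological preliminaries}\label{sec:tools}

Cohomology is taken over $\Fb$, complexes are bounded and constructible, and
Tate twists are omitted. Fix an odd prime $\ell$ larger than the degree of every
symmetric group that occurs. The coefficient field is $\Q_\ell$ in (C1) and in
Section~\ref{sec:large}, and $\F_\ell$ elsewhere. Betti numbers over $\Q_\ell$
are at most those over $\F_\ell$.

We write $\AS(f)$ for the rank one sheaf of the cover $v^2+v=f$. The perverse
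$t$-structure is indexed so that a lisse sheaf on a smooth variety of dimension
$a$ lies in $\pD^{\le a}\cap\pD^{\ge a}$. We use the following standard results.

\begin{itemize}
\item[(C1)] The number of $F$-points of a variety over $F$ is the alternating
sum of the traces of Frobenius on the groups $H^i_c$. The eigenvalues on $H^i_c$
have absolute value at most $q^{i/2}$ \cite{WeilII}. For a subvariety of $\A^n$
defined by $r$ equations of degree at most $d$, we have
$\sum_i\dim H^i_c\le6\cdot2^r(rd+3)^{n+1}$ \cite{KatzBetti}. This is at most
$(2M)^{5M}$ if $n,r,d\le2M$ and $M\ge100$.

\item[(C2)] Direct images under open immersions and finite maps preserve
$\pD^{\ge a}$. If $T$ is affine and $K\in\pD^{\ge a}(T)$, then $H^i_c(T,K)=0$ for
$i<a$ \cite[\S4.1]{BBD}. Consequently, if $K\in\pD^{\ge n}(\PP^n)$ and
$Y\subseteq\PP^n$ is a linear subspace, then
\[
H^i(\PP^n,K)\longrightarrow H^i(Y,K)\quad\text{is injective for }i\le\dim Y,
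\]
because the complement of $Y$ is covered by $n-\dim Y$ affine open sets.

\item[(C3)] For varieties over the line with coordinate $\eps$, the nearby cycle
functor $R\Psi$, from the generic fibre to the fibre $\eps=0$, is perverse
$t$-exact. It commutes with external tensor products over the line
\cite[\S4]{Illusie}. If $\jmath$ is the inclusion of $\{\eps\ne0\}$, then
$R\jmath_*K|_{\eps=0}=R\Gamma(I,R\Psi K)$, where $I$ is the inertia group.
\end{itemize}

\begin{lemma}\label{lem:kunneth}
Let $U_0,\ldots,U_r$ be varieties over the $\eps$-line, and let $K_l$ be a
complex on $U_l\cap\{\eps\ne0\}$. For $l\ge1$, let $z_l\in U_l$ be a point with
$\eps=0$ such that $(R\Psi K_l)_{z_l}$ lies in degrees at least $b_l$. Put
$b=b_1+\cdots+b_r$. On the fibre product, restrict
$R\jmath_*(K_0\boxtimes\cdots\boxtimes K_r)$ to
$(U_0)_{\eps=0}\times\{(z_1,\ldots,z_r)\}$, and call the result $M$.
\begin{itemize}
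\item[(a)] If $K_0$ lies in degrees at least $0$, then $M$ lies in degrees at
least $b$.
\item[(b)] If $U_0$ is smooth of relative dimension $a$ and $K_0$ is a lisse
sheaf, then $M\in\pD^{\ge a+b}$.
\end{itemize}
\end{lemma}

\begin{proof}
By (C3), $M=R\Gamma\bigl(I,R\Psi K_0\otimes\bigotimes_{l\ge1}(R\Psi K_l)_{z_l}\bigr)$.
Both $R\Psi$ and $R\Gamma(I,-)$ are left exact for the ordinary and the perverse
$t$-structures.
\end{proof}

We identify a partition $\lambda$ of $n$ with an irreducible representation of
$S_n$, and call $n-\lambda_1$ its \emph{depth}. It has a nonzero vector fixed by
$S_{n-t}$ if and only if its depth is at most $t$. Every constituent $\pi$ of its
restriction to a smaller symmetric group has $\pi_1\le\lambda_1$. An
$S_n$-torsor $X\to V$ defines a lisse sheaf $\cL_\lambda$ on $V$, and $\lambda$
occurs in $H^i(X)$ if and only if $H^i(V,\cL_\lambda)\ne0$.

\begin{lemma}\label{lem:pieri}
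Let $\lambda$ be a partition of $n$ of depth $\delta$. Suppose that
$\delta\le t\le n$ and $\lambda_2<t-2i$. If all $S_t$-constituents of the space of
$S_{n-t}$-invariants of $\lambda$ have depth at most $2i$, then $\delta\le2i$.
\end{lemma}

\begin{proof}
By Pieri's rule, these constituents are the partitions $\pi$ of $t$ with
$\lambda_{a+1}\le\pi_a\le\lambda_a$ for all $a$. One of them has
$\pi_1=\max\{\lambda_2,t-\delta\}$, and its depth is
$\min\{t-\lambda_2,\delta\}$.
\end{proof}

For a finite set $T\subseteq\A^1$, let $\Conf_n(T)$ be the space of $n$ ordered
distinct points of $\A^1\setminus T$. Put $\Conf_n=\Conf_n(\varnothing)$. The next
lemma is well known.

\begin{lemma}\label{lem:conf}
The group $H^i(\Conf_n(T))$ has dimension at most
$\bigl(\binom n2+n|T|\bigr)^i$, and its constituents have depth at most $2i$.
\end{lemma}

\begin{proof}
By the Gysin sequence and induction on the number of hyperplanes, the
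cohomology of a hyperplane complement is generated by the Kummer classes of the
defining linear functions. Here a product of $i$ such classes involves at most
$2i$ coordinates, and it is fixed by all permutations of the others.
\end{proof}

\section{Syndromes of large complexity}\label{sec:large}

\begin{proposition}\label{prop:large}
Let $100\le e<n\le2e-1$ and $s\in F^e$. Put
\[
D=n-e,\qquad \delta=\tfrac12\max\{D,\;n-c(s)\}.
\]
If $\delta<D-1$, then the number of $x\in F^n$ with $\sum_ah_e(x_a)=s$ differs
from $q^D$ by at most $(2e)^{5e}q^{(D+\delta+1)/2}$.
\end{proposition}

\begin{proof}
Define $p:\A^n\to\A^e$ by $p(x)=\sum_ah_e(x_a)$. We compare $p^{-1}(s)$ with a
general fibre.

\emph{The general fibre.} The Fourier transform of $Rp_!\Q_\ell$ has stalk
\[
R\Gamma_c\bigl(\A^1,\AS(\xi\cdot h_e(x))\bigr)^{\otimes n}[e]
\]
at $\xi\in\A^e$. For $\xi\ne0$ the polynomial $\xi\cdot h_e(x)$ has odd degree, so
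the stalk is concentrated in degree $n-e$. For $\xi=0$ it is a line in degree
$2n-e$. The Fourier transform is a perverse $t$-exact equivalence
\cite[\S\S1.2--1.3]{Laumon}. Hence $Rp_!\Q_\ell$ is an extension of $\Q_\ell[-2D]$
by an object of $\pD^{\le n}$. A general fibre of $p$ therefore has
\begin{equation}\label{eq:generic}
H^i_c=0\quad(D<i<2D),\qquad \dim H^{2D}_c=1 .
\end{equation}

\emph{Local acyclicity.} Let $\mathcal F$ be the constant sheaf on the graph of
$p$, extended by zero to $(\PP^1)^n\times\A^e$. Where $x_1,\ldots,x_e$ are finite
and distinct, the map
\[
(x,s')\longmapsto\Bigl(s'+\sum_{a\le e}h_e(x_a),\ (x_{e+1},\ldots,x_n),\ s'\Bigr)
\]
is \'etale, since its Jacobian is the Vandermonde determinant in
$x_1^2,\ldots,x_e^2$. The sheaf $\mathcal F$ is pulled back from the first two
factors of the target. So it is universally locally acyclic over $\A^e$ at these
points \cite[Th.~finitude, 2.16]{SGA}. By symmetry, local acyclicity above $s$ can
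fail only on the set $\Sigma$ of those $z\in(\PP^1)^n$ which have fewer than $e$
distinct finite coordinates and for which $(z,s)$ lies in the closure of the
graph.

We claim that $\dim\Sigma\le\delta$. Write $s=(s_1,s_3,\ldots,s_{2e-1})$ and put
$s_{2j}=s_j^2$. With $x_a=v_a/u_a$ and $f(t)=\prod_a(u_a+v_at)$, the congruence
\[
tf'(t)\equiv f(t)\sum_{j=1}^{2e}s_jt^j\pmod{t^{2e+1}}
\]
holds on the graph, and hence on its closure. Evaluate it at $z\in\Sigma$ and
divide by the largest power of $t$ dividing $f$. This shows that $z$ has an even
number $2k$ of infinite coordinates, and that the first $e-k$ odd power sums of
its finite coordinates are the first $e-k$ entries of $s$.

Suppose that $d$ nonzero finite values occur in $z$ with odd multiplicity, and $j$
with positive even multiplicity. Then
\[
d+j<e,\qquad d+2j+2k\le n,\qquad c(s)\le d+2k .
\]
The $d$ values satisfy $e-k$ equations with a Vandermonde Jacobian. So the points
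with given $d,j,k$ form a set of dimension at most $j+\max\{0,d-e+k\}$. Now
$j\le(n-c(s))/2$, while $j+d-e+k\le\min\{k,D-k\}\le D/2$. This proves the claim.
Since $p$ is smooth along $p^{-1}(s)\setminus\Sigma$, we also get
$\dim p^{-1}(s)\le D$.

\emph{Comparison.} Restrict the family to a general line through $s$. The
complex of vanishing cycles of $\mathcal F$ is supported on $\Sigma$, and it lies in
$\pD^{\le D}$ by (C3). Its cohomology therefore vanishes in degrees above
$D+\delta$ \cite[4.2.4]{BBD}. As $(\PP^1)^n$ is proper, \eqref{eq:generic} holds
for $p^{-1}(s)$ in all degrees above $D+\delta+1$. Now apply (C1).
\end{proof}

\section{The geometric construction}\label{sec:geometry}

For $D\ge1$, let $X_D\subseteq\A^{2D}$ be the variety of ordered roots of the
polynomials
\[
A(x^2)+x,\qquad A\text{ monic of degree }D .
\]
These polynomials have derivative $1$. Hence $X_D$ is an \'etale $S_{2D}$-torsor
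over the space $\A^D$ of polynomials $A$. This section proves the following
theorem.

\begin{theorem}\label{thm:stability}
If $D\ge250i$, then every constituent of $H^i(X_D)$ has depth at most $2i$.
\end{theorem}

We begin with a normal form for colliding roots. Let $(R,\mathfrak m)$ be the
henselization of a smooth variety at a closed point. A polynomial in $R[x]$ with
nonzero reduction factors uniquely as a monic polynomial congruent to a power of
$x$, times a polynomial whose constant term is a unit. We call the first factor
its \emph{Weierstrass factor}. The finite $R$-scheme defined by this factor is the
\emph{cluster} of the polynomial at $0$.

\begin{lemma}\label{lem:normal}
Let $\eps\in\mathfrak m$, let $\nu\ge1$ be odd, and let $A=\sum a_jy^j\in R[y]$.
Suppose that $\mu\ge1$, that $a_0,\ldots,a_{\mu-1}\in\mathfrak m$, and that $a_\mu$
is a unit. Then there is $B=y^\mu+\sum_{j<\mu}b_jy^j\in R[y]$ such that
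\[
A(x^2)+\eps x^\nu\qquad\text{and}\qquad B(x^2)+\eps x^\nu
\]
have $R$-isomorphic clusters at $0$. Moreover $(b_j)_{j<\mu}=M(a_j)_{j<\mu}$ for a
lower triangular $M\in\mathrm{GL}_\mu(R)$. If $\mu=\nu=1$, then
$M\equiv a_1\pmod{\mathfrak m}$.
\end{lemma}

\begin{proof}
Over the completion $\widehat R$, we look for $B$ and a unit
$V\in\widehat R[[y]]$ with
\begin{equation}\label{eq:normal}
V^\nu A=B(yV^2).
\end{equation}
Modulo $\mathfrak m$ we have $A=y^\mu U$ with $U(0)\ne0$. There we take $B=y^\mu$
and $V^{2\mu-\nu}=U$, which is solvable because $2\mu-\nu$ is odd.

Suppose that \eqref{eq:normal} holds modulo $\mathfrak m^r$. Add corrections
$\dot V$ and $\dot B$ with coefficients in $\mathfrak m^r$ and $\deg\dot B<\mu$.
Modulo $\mathfrak m^{r+1}$ the square $V^2$ does not change, so the difference of
the two sides changes by
\[
V^{\nu-1}y^\mu U\dot V+\dot B(yV^2).
\]
This can be any series with coefficients in $\mathfrak m^r/\mathfrak m^{r+1}$. Thus
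\eqref{eq:normal} has a solution.

In the coordinate $\tilde x=xV(x^2)$ we now have
$V(x^2)^\nu\bigl(A(x^2)+\eps x^\nu\bigr)=B(\tilde x^2)+\eps\tilde x^\nu$. Reducing
\eqref{eq:normal} modulo $y^\mu$ gives $M$, with diagonal entries
$V(0)^{\nu-2j}$. This proves the lemma over $\widehat R$. The matrix $M$, the
Weierstrass factorizations and the isomorphism of clusters form a solution of
finitely many polynomial equations over $R$. By Artin approximation
\cite[Theorem~1.10]{Artin}, there is a solution in $R$ with the same reduction
modulo $\mathfrak m$.
\end{proof}

Let $Z_D=\A^D\times\A^1$ be the space of polynomials $A(x^2)+\eps x$ with $A$ monic
of degree $D$. Its origin is the polynomial $x^{2D}$. A partition $\pi$ of $2D$
defines a lisse sheaf $\cM_\pi$ on the locus $\eps\ne0$.

\begin{lemma}\label{lem:vertex}
If $\pi$ does not occur in $H^i(X_D)$ for any $i<b$, then the stalk of
$R\Psi\cM_\pi$ at the origin lies in degrees at least $b$.
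\end{lemma}

\begin{proof}
Scaling the roots gives an action of $\Gm$ on $Z_D$ with positive weights, and
$\cM_\pi$ is equivariant. So each $(R^i\Psi\cM_\pi)_0$ is a representation of $I$
isomorphic to all its pullbacks under $\eps\mapsto a\eps$, $a\in\Fb^\times$.

Such a representation is tame; compare \cite[Proposition~4.1.6]{KatzGKM}. Indeed,
as $\Fb^\times$ is divisible, it fixes the class of each absolutely irreducible
constituent. That constituent then descends along the cyclic cover
$\eps\mapsto\eps^t$ for every odd $t$. Its Swan conductor is thus divisible by
every odd $t$, and so it is zero.

Hence $(R\Psi\cM_\pi)_0$ is the direct limit of the stalks at the origin of
$R\jmath_*\cM_\pi$, formed after the base changes $\eps=\eta^{(2D-1)t}$ with $t$
odd. Give $\eta$ weight $1$ and the roots weight $t$. For an equivariant complex
on an affine space with positive weights, the stalk at the origin equals the
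global cohomology \cite{Springer,Braden}. The action identifies $\{\eta\ne0\}$
with $\Gm\times\{\eta=1\}$. So each of these stalks is
$R\Gamma(\Gm,\F_\ell)\otimes R\Gamma(\A^D,\cL_\pi)$, which lies in degrees at least $b$.
\end{proof}

Any $D$ distinct roots of $A(x^2)+x$ can be prescribed freely, and this controls
the constituents with $\lambda_1\ge D$. The induction needs slightly more, which
the next two lemmas supply.

\begin{lemma}\label{lem:AS}
Let $\varphi\in\Fb[x]$ with $\varphi'\ne0$. On $\Conf_n$ put
\[
\Theta_\varphi=\sum_{a=1}^n\frac{\varphi(x_a)}{\prod_{b\ne a}(x_a+x_b)^2}.
\]
If $n\ge20i+12$, then $H^i(\Conf_n,\AS(\Theta_\varphi))=0$.
\end{lemma}

\begin{proof}
Let $K$ be the derived direct image of $\AS(\Theta_\varphi)$ on $(\PP^1)^n$. We
apply (C2) to its pushforward to the space $\PP^n$ of effective divisors of degree
$n$ on $\PP^1$.

Choose distinct $\alpha_1,\ldots,\alpha_{2i+1}\in\Fb$ at which $\varphi'$ does not
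vanish. The divisors containing $[\infty]+2\sum_l[\alpha_l]$ form a linear space of
dimension $n-4i-3$. Let $Y$ be a general $i$-dimensional subspace of it. Then every
divisor in $Y$ has multiplicity exactly $2$ at $i+1$ or more of the $\alpha_l$. It
also has at least $n/2$ simple finite points, because the divisors with fewer form
a set of dimension less than $3n/4\le(n-4i-3)-i$. It suffices to show that $K_z$
lies in degrees at least $i+1$ for every $z\in(\PP^1)^n$ above $Y$.

Let $I_0$ be the set of indices of $i+1$ of these double points, $I_2$ the set of
indices of the simple finite points, and $I_1$ the set of remaining indices. Then
$|I_1|\le|I_2|$. Put
\[
\eps=\prod_{a:\,z_a=\infty}x_a^{-1},
\]
a function of $x_{I_1}$ that vanishes at $z$. We examine the terms of
$\Theta_\varphi$ near $z$.

The terms indexed by $I_2$ are regular at $z$, so they do not affect the sheaf
\'etale locally.

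Let $\{a,b\}\subseteq I_0$ be the pair above $\alpha_l$. The function
$W(x)=\eps^{-1}\prod_{j\ne a,b}(x+x_j)^{-1}$ is a unit near $(\alpha_l,z)$, and
$(\varphi W^2)'=\varphi'W^2$ is nonzero there. Hence the pair contributes
\[
\eps^2\,\frac{(\varphi W^2)(x_a)+(\varphi W^2)(x_b)}{(x_a+x_b)^2}=\frac{\eps^2}{u_l},
\]
where $u_l$ is a unit times $x_a+x_b$.

Finally, let $Q=\prod_{j\notin I_1}(x+x_j)$, of degree $n'$. Regard $Q-x^{n'}$ as a
section of $\mathcal O(n'-1)$, and let $v$ be its restriction to the divisor
$\sum_{a\in I_1}[x_a]$. The pair $(x_{I_1},v)$ is a point of a vector bundle $U_0$ of
rank $|I_1|$ over a neighbourhood of $z_{I_1}$. The terms indexed by $I_1$ depend
only on this point. The first-order variations of $Q$ produced by $x_{I_2}$ are the
products of $\prod_{j\in I_0}(x+z_j)$ with all polynomials of degree less than
$|I_2|$. Since $|I_2|\ge|I_1|$, they give all variations of $v$.

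It follows that $x\mapsto((x_{I_1},v),(u_l)_l)$ is smooth at $z$. Its target is the
fibre product, over the $\eps$-line, of $U_0$ and $i+1$ planes with coordinates
$(\eps,u_l)$. Over $\eps\ne0$, the coordinates $u_l/\eps^2$ turn it into an ordinary
product. So there $K$ is locally the pullback of the external product of a complex
in degrees at least $0$ with the direct images $K_l$ of the sheaves
$\AS(\eps^2/u_l)$.

By wild ramification, $K_l$ is the extension by zero across $u_l=0$. The Milnor
fibre of the plane at the origin is connected and meets $u_l=0$, so
$(R^0\Psi K_l)_0=0$. Lemma~\ref{lem:kunneth}(a), with every $b_l=1$, completes the
proof.
\end{proof}

\begin{lemma}\label{lem:beyond}
Let $i\ge1$ and $D\ge250i$. If $\lambda$ occurs in $H^i(X_D)$ and
$\lambda_1\ge D-5i$, then $\lambda$ has depth at most $2i$.
\end{lemma}

\begin{proof}
Put $j=5i$ and $n=D+j$. The quotient $W=X_D/S_{2D-n}$ is smooth of dimension $D$.
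It is the locus in $\Conf_n$ where some polynomial of degree less than $D$ takes
the value $x_a+x_a^{2D}$ at $x_a^2$ for every $a$. By Lagrange interpolation, this
means that $\Theta_{\varphi_\xi}=0$ for all $\xi\in\A^j$, where
\[
\varphi_\xi=(x+x^{2D})\sum_{l=0}^{j-1}\xi_lx^{2l}.
\]
The function $\Theta_{\varphi_\xi}$ is linear in $\xi$, so
\[
H^{2D-i}_c(W)=H^{2n-i}_c\bigl(\Conf_n\times\A^j,\AS(\Theta_{\varphi_\xi})\bigr).
\]

For $\xi\ne0$ we have $\varphi_\xi'\ne0$, and $n\ge20(i+2j)+12$. By
Lemma~\ref{lem:AS} and Poincar\'e duality, the fibre above $\xi$ has no compactly
supported cohomology in degrees at least $2n-i-2j$. So the open set $\xi\ne0$ has
none in degree $2n-i$. Restriction to $\xi=0$ therefore embeds $H^{2D-i}_c(W)$ in
$H^{2n-i}_c(\Conf_n)$, equivariantly for $S_n$.

By duality and Lemma~\ref{lem:conf}, the constituents of
$H^i(W)=H^i(X_D)^{S_{2D-n}}$ have depth at most $2i$. The depth of $\lambda$ is at
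most $n$, and $\lambda_2\le D<n-2i$. Hence Lemma~\ref{lem:pieri} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stability}]
For $i=0$ we show that $X_D$ is irreducible. Taking logarithmic derivatives shows
that it is the affine part of the subscheme
\[
p_1=p_3=\cdots=p_{2D-3}=0,\qquad p_{2D-1}=T^{2D-1}
\]
of $\PP^{2D}$. The Jacobian has rank $D$ wherever the $x_a$ take at least $D$
values. The other points lie on $T=0$ and form a set of dimension at most $D-2$.
So the subscheme is a normal complete intersection of positive dimension, and
hence irreducible.

Now let $i\ge1$, and use induction on $D$. By Lemma~\ref{lem:beyond}, it suffices to
prove that $H^i(\A^D,\cL_\lambda)=0$ when $\lambda_1<D-5i$.

\emph{Reduction to strata.} Let $\jmath:\A^D\to\PP^D$ be the inclusion in the space
of points $[\eps:C]$ with $\deg C<D$, where $[\eps:C]$ represents
\[
\eps x^{2D}+C(x^2)+\eps x .
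\]
Put $K=R\jmath_*\cL_\lambda$ and $\mu=\lfloor(D-1-i)/2\rfloor$. The linear space
\[
Y=\{[0:C]:\ y^\mu(y+1)^\mu\text{ divides }C\}
\]
has dimension at least $i$. Stratify it by the exact multiplicities
$\mu_0,\mu_1\ge\mu$ of the roots $0$ and $1$ of $C$. Each stratum $T$ is affine of
dimension $a=D-1-\mu_0-\mu_1$. By (C2), it is enough to show that
\begin{equation}\label{eq:stratum}
K|_T\in\pD^{\ge i+1},
\end{equation}
for then $H^i_c(T,K)=0$ for every $T$, and so $H^i(Y,K)=0$. Condition
\eqref{eq:stratum} is \'etale local.

\emph{Local coordinates.} Fix $z=[0:C_z]\in T$, and let $R$ be the henselization of
$\PP^D$ at $z$. Regard $C_z$ as a form of degree $D$, with zeros $\beta\in\PP^1$ of
multiplicities $\mu_\beta$. Thus $\mu_\infty\ge1$. Over $R$, the roots fall into
clusters of degrees $2\mu_\beta$ at the points $x=\sqrt\beta$.

In the coordinate $t=1/x$, our polynomial has the form
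$\tilde A(t^2)+\eps t^{2D-1}$ with $\tilde A(0)=\eps$. Lemma~\ref{lem:normal}
replaces $\tilde A$ by a monic polynomial with constant term $E\eps$, where $E$ is a
unit. After scaling $t$ by a $(2D-1)$-th root of $E$ and dividing by a unit, the
cluster at infinity becomes that of
\[
B_\infty(t^2)+\eps't^{2D-1},\qquad B_\infty(0)=\eps',
\]
where $B_\infty$ is monic of degree $\mu_\infty$ and $\eps'/\eps$ is a unit. At a
finite $\beta$, translate $x$ by $\sqrt\beta$, multiply by $\eps'/\eps$, and apply
Lemma~\ref{lem:normal}. The cluster becomes that of $B_\beta(x^2)+\eps'x$, with
$B_\beta$ monic of degree $\mu_\beta$.

Together, the $B_\beta$ with $\beta\in\PP^1$ have $D$ non-leading coefficients. By
Lemma~\ref{lem:normal}, these generate the same ideal as $\eps$ and the first
$\mu_\beta$ Taylor coefficients of $C$ at each $\beta$. That ideal is $\mathfrak m$, so
they are \'etale coordinates at $z$. Likewise, $T$ is cut out by $\eps'$ and the
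non-leading coefficients of $B_0$ and $B_1$.

So near $z$ the space $\PP^D$ is \'etale locally the fibre product, over the
$\eps'$-line, of $Z_{\mu_0}$, $Z_{\mu_1}$ and a smooth $U_0$ of relative dimension
$a$. All clusters other than those at $0$ and $1$ are pulled back from $U_0$. Restrict
$\lambda$ to the product of the symmetric groups of the clusters. This writes
$\cL_\lambda$ locally as a direct sum of sheaves
\[
\mathcal G\boxtimes\cM_{\pi^{(0)}}\boxtimes\cM_{\pi^{(1)}},
\]
where $\mathcal G$ is lisse and $\pi^{(l)}$ is a partition of $2\mu_l$ with first part
at most $\lambda_1$.

\emph{The induction step.} The depth of $\pi^{(l)}$ exceeds
$2\mu-D+5i\ge4i-2\ge2i$. Let $b_l\le\infty$ be the least degree in which $\pi^{(l)}$
occurs in the cohomology of $X_{\mu_l}$. Suppose that $a+b_0+b_1\le i$. Then
$\pi^{(l)}$ has depth greater than $2b_l$, and the theorem for $\mu_l<D$ gives
$\mu_l\le250b_l-1$. Hence
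\[
D=1+a+\mu_0+\mu_1\le a+250(b_0+b_1)-1<250i,
\]
contrary to the hypothesis. Thus $a+b_0+b_1\ge i+1$ for every summand, and
\eqref{eq:stratum} follows from Lemmas~\ref{lem:vertex} and~\ref{lem:kunneth}(b).
\end{proof}

\section{Split polynomials with constant derivative}\label{sec:split}

We now impose a prescribed factor and prescribed leading coefficients.

\begin{proposition}\label{prop:split}
Let $g\in F[x]$ be monic and squarefree of degree $d$. Let $\gamma\in F^\times$,
$k\ge1$ and $a_1,\ldots,a_{k-1}\in F$. Suppose that $N\ge100(d+k)$ and
$q\ge(2N)^{3600}$. Then there are $a_k,\ldots,a_N\in F$ such that
\[
x^{2N}+a_1x^{2N-2}+\cdots+a_{N-1}x^2+a_N+\gamma x
\]
is the product of $g$ and $2N-d$ distinct linear factors over $F$.
\end{proposition}

\begin{proof}
Put $\kappa=d+k$, $D=N-\kappa+1$ and $n=2N-d$, and define $G$ by $G(x^2)=g(x)^2$.
Write the displayed polynomial as $A(x^2)+\gamma x$. Since $g$ is squarefree,
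divisibility by $g$ prescribes the class of $A$ modulo $G$. So the polynomials $A$
with this property and the given leading coefficients form an affine space
\[
V=\{A_0+GC:\ \deg C<D\}
\]
over $F$. Let $X\subseteq\A^n$ be the $S_n$-torsor over $V$ of ordered roots of
$(A(x^2)+\gamma x)/g$. We must show that $X(F)\ne\varnothing$. In studying the
cohomology of $X$, we may scale and translate $x$ over $\Fb$ so that $\gamma=1$ and
$g(0)\ne0$.

Fix $0\le i\le N/300$, and put
\[
\eta=4i+2\kappa,\qquad u=4\eta+2i,\qquad \mu=D-1-u=N-9\kappa-18i .
\]
Then $\mu\ge0.85N>250i$. Steps 1--3 prove that
\begin{equation}\label{eq:longrow}
H^i(V,\cL_\lambda)=0\qquad\text{if }\lambda_1<2\mu-2i .
\end{equation}

Let $\jmath:V\to\PP^D$ be the inclusion in the space of points $[\eps:C]$, which
represent
\[
\eps A_0(x^2)+G(x^2)C(x^2)+\eps x .
\]
Let $L\cong\PP^u$ consist of the points $z=[0:y^\mu B]$ with $\deg B\le u$. For
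$z\in L$, regard $Gy^\mu B$ as a form of degree $N$, with zeros $\beta\in\PP^1$ of
multiplicities $\mu_\beta$. Call $\beta$ \emph{free} if it is a finite simple root of
$B$ with $\beta G(\beta)\ne0$. Call the other zeros, except $0$, \emph{special}.

The points of $L$ with fewer than $u-2i$ free zeros form a set of dimension less
than $u-i$. We discard them. At the remaining points,
\begin{equation}\label{eq:special}
(\mu_0-\mu)+\sum_{\beta\text{ special}}\mu_\beta\le N-\mu-(u-2i)=\eta/2 .
\end{equation}

\emph{Step 1: the clusters.} We work in the henselization $R$ of the affine space of
pairs $(\eps,C)$ at a lift of $z$. By Lemma~\ref{lem:normal}, the cluster at $0$ is
pulled back from $Z_{\mu_0}$ by $\eps$ and $\mu_0$ further functions. Modulo $d\eps$,
their differentials span the same space as those of the first $\mu_0$ Taylor
coefficients of $C$ at $0$.

At a special $\beta$, use the coordinate $t=x+\sqrt\beta$ or $t=1/x$. Our polynomial
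becomes $\eps f_0(t)+f_1(t)\tilde C(t^2)$. Here $f_0,f_1\in\Fb[t]$ are fixed, and
$\tilde C$ is the Taylor expansion at $\beta$ of $C$, regarded as a form of degree
$D-1$. Let $W$ be the Weierstrass factor. Replacing $\tilde C(t^2)$ by its remainder
modulo $W^2$ leaves the Weierstrass factor unchanged. The remainder is a polynomial in
$t^2$ with $2\mu_\beta$ coefficients. They agree modulo $\mathfrak m^2$ with the first
$2\mu_\beta$ coefficients of $\tilde C$, because the non-leading coefficients of $W^2$
lie in $\mathfrak m^2$. So this cluster, with the root of $g$ removed if it contains
one, is pulled back by $\eps$ and these $2\mu_\beta$ functions. The family from which it
is pulled back is again \'etale where $\eps\ne0$.

Let $\mathcal S$ be the list of all functions just introduced, including $\eps$. By
\eqref{eq:special} and Hermite interpolation, their differentials at $z$ are
independent. Their common kernel consists of the vectors $(0,\Pi H)$, where
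\[
\Pi=y^{\mu_0}\prod_{\substack{\beta\text{ special}\\ \beta\ne\infty}}(y+\beta)^{2\mu_\beta},
\qquad
\deg H\le D-1-\mu_0-2\sum_{\beta\text{ special}}\mu_\beta .
\]
By \eqref{eq:special}, every $H$ of degree at most $u-\eta$ is allowed.

At a free $\beta$, Lemma~\ref{lem:normal} identifies the cluster with that of
$x^2+\eps x+b_\beta$, whose sign character is $\AS(b_\beta/\eps^2)$. The last
assertion of that lemma gives
\[
db_\beta(0,\dot C)=G(\beta)^2\beta^\mu B'(\beta)\,\dot C(\beta).
\]
For a set $J$ of free zeros, put $b_J=\sum_{\beta\in J}b_\beta$.

\emph{Step 2: independence of $db_J$.} We show that, for all $z\in L$ outside a set of
dimension less than $u-i$, no $db_J$ with $J\ne\varnothing$ lies in the span of the
differentials of $\mathcal S$.

Write $B=B_JB^*$ with $B_J=\prod_{\beta\in J}(y+\beta)$, and put
$\Gamma=G^2y^\mu\Pi B^*$. Note that $B^*$ determines $\Pi$, and hence $\Gamma$. Let
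$E$ be the remainder of $\Gamma(B_J')^2$ modulo $B_J$. It is nonzero, and
\[
db_J(0,\Pi H)=\sum_{\beta\in J}\frac{E(\beta)H(\beta)}{B_J'(\beta)} .
\]
This is the coefficient of $y^{-1}$ in the expansion of $EH/B_J$ at infinity. If it
vanishes whenever $\deg H\le u-\eta$, then $0\le\deg E\le|J|-u+\eta-2$. In that case
$E$ and $B^*$ both have degree at most $\eta-2$.

Fix $|J|$, $E$ and $B^*$. The monic polynomial $B_J$ divides $\Gamma(B_J')^2+E$. If
the latter is nonzero, each value of $B_J'$ leaves finitely many choices of $B_J$. If it
is zero, then $B_J'$ is determined. Both the image and the fibres of $B_J\mapsto B_J'$
have dimension at most $(u+1)/2$. So the exceptional points $z$ form a set of dimension
at most
\[
2(\eta-1)+\frac{u+1}2<u-i .
\]

\emph{Step 3: vanishing.} A general $i$-dimensional linear subspace $Y\subseteq L$
avoids the two exceptional sets. Near a lift of $z\in Y$, the sheaf $\cL_\lambda$ is a
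direct sum of sheaves
\[
\cM_\pi\otimes\mathcal G\otimes\AS(b_J/\eps^2),
\]
where $\pi$ is a partition of $2\mu_0$ with $\pi_1\le\lambda_1$, and $\mathcal G$ comes
from the special clusters. The functions in $\mathcal S$, together with $b_J$ if
$J\ne\varnothing$, define a smooth map. Along it, the summand is the pullback of an
external product, over the $\eps$-line, of $\cM_\pi$ and a lisse sheaf.

If $\lambda_1<2\mu-2i$, then $\pi$ has depth greater than $2i$. By
Theorem~\ref{thm:stability}, it does not occur in the cohomology of $X_{\mu_0}$ in
degrees at most $i$. By Lemmas~\ref{lem:vertex} and~\ref{lem:kunneth}(a) and smooth
base change, $R\jmath_*\cL_\lambda|_Y$ lies in degrees at least $i+1$. Now (C2) gives
\eqref{eq:longrow}.

\emph{Step 4: counting points.} By \eqref{eq:longrow}, a constituent $\lambda$ of
$H^i(X)$ has depth at most
\[
n-2\mu+2i\le18\kappa+38i<N/3<D-2i .
\]
Let $T$ be the set of roots of $g$. For $t\le D$, interpolation shows that $X/S_{n-t}$
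is an affine space bundle over $\Conf_t(T)$. Taking $t=D$, Lemmas~\ref{lem:conf}
and~\ref{lem:pieri} show that $\lambda$ has depth at most $2i$. So $H^i(X)$ is spanned
by $\binom n{2i}$ translates of its subspace of $S_{n-2i}$-invariants. Taking $t=2i$,
we obtain
\[
\dim H^i(X)\le\binom n{2i}\dim H^i\bigl(\Conf_{2i}(T)\bigr)\le n^{4i}
\qquad(0\le i\le N/300).
\]

In particular, the smooth variety $X$ is geometrically connected. It is defined in
$\A^n$ by at most $n$ equations of degree at most $n$. Poincar\'e duality and (C1) give
\[
\frac{|X(F)|}{q^D}\ge1-\sum_{i\ge1}\Bigl(\frac{(2N)^4}{\sqrt q}\Bigr)^i-(2N)^{5N}q^{-N/600}>0 .\qedhere
\]
\end{proof}

\section{Explicit thresholds and consequences}\label{sec:effective}

The two ranges of complexity combine as follows.

\begin{proposition}\label{prop:upper}
Let $e\ge2500$, $q\ge(2e)^{10000}$ and $s\in F^e$.
\begin{itemize}
\item[(a)] If $c(s)>e/120$, then $w(s)\le2e-\lfloor e/240\rfloor$.
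\item[(b)] If $c(s)\le e/120$, then $w(s)\le2e+1-c(s)$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Apply Proposition~\ref{prop:large} with $n=2e-\lfloor e/240\rfloor$. Then
\[
D-\delta=\tfrac12\min\{D,\;n+c(s)-2e\}\ge e/480,
\]
so $(D-\delta-1)/2\ge e/1200$. Since $q^{e/1200}>(2e)^{5e}$, the equation
$\sum_ah_e(x_a)=s$ has a solution in $F^n$. Deleting zero entries and pairs of equal
entries leaves at most $n$ columns with sum $s$.

(b) Let $(g_0,k_0)$ be the presentation of size $c=c(s)$. By
Proposition~\ref{prop:lower}, $g_0\in F[x]$. Put $N=e-k_0+1$ and $s'=s+\sigma(g_0)$, so
that the first $N-1$ coordinates of $s'$ vanish. Let $\gamma\ne0$ be its $N$-th
coordinate if $k_0\ge1$, and let $\gamma=1$ if $k_0=0$.

For $\Phi=x^{2N}+a_1x^{2N-2}+\cdots+a_N+\gamma x$, logarithmic differentiation gives
\[
\sum_{j\ge1}p_j(\Phi)t^j=
\frac{\gamma t^{2N-1}}{1+a_1t^2+\cdots+a_Nt^{2N}+\gamma t^{2N-1}} .
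\]
Thus $p_j(\Phi)=0$ for $j<2N-1$, and $p_{2N-1}(\Phi)=\gamma$. For $1\le l<k_0$, the power
sum $p_{2N-1+2l}(\Phi)$ equals $\gamma a_l$ plus a polynomial in $a_1,\ldots,a_{l-1}$.
Put $k=\max\{k_0,1\}$. We can then choose $a_1,\ldots,a_{k-1}\in F$ so that
$\sigma(\Phi)=s'$ for all values of the other coefficients.

Take $g=xg_0$. We have $\deg g+k\le c+2\le N/100$ and $q\ge(2N)^{3600}$. By
Proposition~\ref{prop:split}, we can choose $\Phi=gf$ with $f$ split over $F$. Then
$\sigma(f)=s'+\sigma(g_0)=s$, and $\deg f=2N-\deg g_0-1=2e+1-c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:radius}]
The lower bound was noted in Section~\ref{sec:lower}. If $e<2500$, then
$[(2e-3)(2e-1)!]^2<(2e)^{4e}<q$, and \eqref{eq:Cohen} applies. Let $e\ge2500$. A
syndrome of complexity at most $1$ is zero or a column. Every other syndrome has
$w(s)\le2e-1$ by Proposition~\ref{prop:upper}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cosets}]
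By Proposition~\ref{prop:upper}(a), a syndrome of weight $2e+1-c$ has complexity at most
$e/120$. For syndromes of such complexity, Propositions~\ref{prop:lower}
and~\ref{prop:upper}(b) give $w(s)=2e+1-c(s)$, unless $s$ is a sum of $c(s)$ distinct
columns. In that case $w(s)=c(s)$.

So the syndromes of weight $2e+1-c$ are the $q^c-q^{c-1}$ syndromes of complexity $c$,
with the $\binom{q-1}c$ sums of $c$ distinct columns removed. For $c=2$, their
presentations are $(1,1)$ and the pairs $(g,0)$ with $g$ an irreducible quadratic. These
give the two families in the statement.
\end{proof}

Because of the large exponent, Theorem~\ref{thm:radius} improves on \eqref{eq:Cohen}
numerically only once $e$ is in the thousands. Approximate sufficient values of $m$ are
compared below.

\begin{center}
\begin{tabular}{c|c|c}
\toprule
$e$ & Cohen's bound \eqref{eq:Cohen} & Theorem~\ref{thm:radius}\\
\midrule
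$10^4$ & $5.1\cdot10^{5}$  & $1.4\cdot10^5$\\
$10^6$ & $7.8\cdot10^{7}$  & $2.1\cdot10^5$\\
$10^9$ & $1.2\cdot10^{11}$ & $3.1\cdot10^5$\\
\bottomrule
\end{tabular}
\end{center}

\begin{remark}
Our results concern $\rho_1$ only. We do not know whether the bound
$\rho_r\le(r+1)e-1$ of \cite{XYZ}, and with it the value $\rho_2=3e-1$, holds over all
fields of size at least $(2e)^{C(r)}$ for some constant $C(r)$.
\end{remark}

\begin{thebibliography}{99}
\small

\bibitem{AKS} S.~A. Aly, A.~Klappenecker and P.~K. Sarvepalli, On quantum and classical
BCH codes, \emph{IEEE Trans. Inform. Theory} 53 (2007), 1183--1188.

\bibitem{Artin} M.~Artin, Algebraic approximation of structures over complete local
rings, \emph{Publ. Math. IH\'ES} 36 (1969), 23--58.

\bibitem{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, Faisceaux pervers,
\emph{Ast\'erisque} 100 (1982).

\bibitem{BZ} Z.~V. Belinsky and A.~L. Zabokritskiy, Asymptotically tight bounds for
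generalized covering radii of binary primitive BCH codes at all higher orders,
arXiv:2608.23833.

\bibitem{Braden} T.~Braden, Hyperbolic localization of intersection cohomology,
\emph{Transform. Groups} 8 (2003), 209--216.

\bibitem{CEF} T.~Church, J.~S. Ellenberg and B.~Farb, Representation stability in
cohomology and asymptotics for families of varieties over finite fields,
arXiv:1309.6038.

\bibitem{Cohen} S.~D. Cohen, The length of primitive BCH codes with minimal covering
radius, \emph{Des. Codes Cryptogr.} 10 (1997), 5--16.

\bibitem{SGA} P.~Deligne, \emph{Cohomologie \'etale} (SGA $4\frac12$), Lecture Notes in
Math. 569, Springer, 1977.

\bibitem{WeilII} P.~Deligne, La conjecture de Weil II, \emph{Publ. Math. IH\'ES} 52
(1980), 137--252.

\bibitem{EFS} D.~Elimelech, M.~Firer and M.~Schwartz, The generalized covering radii of
linear codes, \emph{IEEE Trans. Inform. Theory} 67 (2021), 8070--8085.

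\bibitem{Helleseth} T.~Helleseth, On the covering radius of cyclic linear codes and
arithmetic codes, \emph{Discrete Appl. Math.} 11 (1985), 157--173.

\bibitem{Illusie} L.~Illusie, Autour du th\'eor\`eme de monodromie locale,
\emph{Ast\'erisque} 223 (1994), 9--57.

\bibitem{KatzGKM} N.~M. Katz, \emph{Gauss Sums, Kloosterman Sums, and Monodromy Groups},
Princeton University Press, 1988.

\bibitem{KatzBetti} N.~M. Katz, Sums of Betti numbers in arbitrary characteristic,
\emph{Finite Fields Appl.} 7 (2001), 29--44.

\bibitem{KT} S.~Kavut and S.~Tutdere, The covering radii of a class of binary cyclic
codes and some BCH codes, \emph{Des. Codes Cryptogr.} 87 (2019), 317--325.

\bibitem{Laumon} G.~Laumon, Transformation de Fourier, constantes d'\'equations
fonctionnelles et conjecture de Weil, \emph{Publ. Math. IH\'ES} 65 (1987), 131--210.

\bibitem{LL} F.~Levy-dit-Vehel and S.~Litsyn, More on the covering radius of BCH codes,
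\emph{IEEE Trans. Inform. Theory} 42 (1996), 1023--1028.

\bibitem{Sawin} W.~Sawin, Square-root cancellation for sums of factorization functions
over short intervals in function fields, \emph{Duke Math. J.} 170 (2021), 997--1026;
arXiv:1809.05137.

\bibitem{Springer} T.~A. Springer, A purity result for fixed point varieties in flag
manifolds, \emph{J. Fac. Sci. Univ. Tokyo Sect. IA Math.} 31 (1984), 271--282.

\bibitem{Tietavainen} A.~Tiet\"av\"ainen, On the covering radius of long binary BCH
codes, \emph{Discrete Appl. Math.} 16 (1987), 75--77.

\bibitem{VS} S.~G. Vl\u adu\c t and A.~N. Skorobogatov, Covering radius for long BCH
codes, \emph{Problems Inform. Transmission} 25 (1989), 28--34.

\bibitem{XYZ} M.~Xiong, C.~H. Yip and F.~Zullo, Asymptotic bounds on generalized
covering radii of binary primitive BCH codes, arXiv:2608.30961.

\end{thebibliography}

\end{document}
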